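\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bd}{\partial}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fr}{\operatorname{fr}}

\begin{document}

\title{Finiteness theorems for the $L^p$ cohomology of subanalytic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{2020 Mathematics Subject Classification:} Primary: 58A12, 32B20; Secondary: 55N33, 58J50

\textbf{Keywords:} $L^p$ cohomology, subanalytic set, Hodge Laplacian, multifiltration

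\begin{abstract}
Valette computed the $L^p$ cohomology of a bounded subanalytic manifold for $p$ close to $1$ and for $p$ large. We prove that it is finite dimensional for all but finitely many $p$, and for every $p$ if the singularities are isolated. In particular, on a compact real analytic set with isolated singularities, of any dimension, the $L^2$ cohomology is finite dimensional and the Hodge Laplacian has discrete spectrum. The proof measures chains by a multifiltration, reminiscent of Friedman's K\"unneth theorem for biperversities, and removes one factor at a time.
\end{abstract}

\section{Introduction}

This paper concerns differential forms of class $L^p$ on singular subsets of Euclidean space. The smooth part of a real algebraic or analytic set inherits a Riemannian metric from the ambient space. The metric is incomplete and its curvature is usually unbounded, so the standard arguments of Hodge theory do not apply. Two basic questions are whether the complex of $L^p$ forms has finite dimensional cohomology and whether, for $p=2$, the Laplacian on forms has discrete spectrum.

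The subject begins with Cheeger's computation of the $L^2$ cohomology of metric cones and horns \cite{Ch}, which Youssin extended to $L^p$ cohomology \cite{Yo}. For complex projective varieties, Cheeger, Goresky, and MacPherson conjectured that $L^2$ cohomology is intersection cohomology \cite{CGM}. This was proved for surfaces by Hsiang--Pati and Nagase \cite{HP,Na} and for isolated singularities by Ohsawa \cite{Oh}. These arguments use either an explicit model for the metric or the K\"ahler identities. A general real singularity offers neither, although Grieser obtained a model for real analytic surfaces with isolated singularities \cite{Gr}.

The most general results in the real case are due to Valette, who computed the $L^p$ cohomology of bounded subanalytic manifolds for $p=\infty$ \cite{V3}, and for $p$ sufficiently large or sufficiently close to $1$ \cite{V4}. At these extremes the groups are topological invariants. For intermediate $p$ they depend on the rates at which the various cycles shrink near the singular set. As far as we know, their finite dimensionality has remained open there, even for $p=2$ and an isolated real singularity.

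\medskip

We settle the problem for isolated singularities, and for arbitrary singularities we settle it for all but finitely many $p$. The full statement is Theorem \ref{T: main}. Here is its most classical special case.

\begin{corollary}\label{C: intro}
Let $Z\subset\R^N$ be a compact real analytic set of pure dimension with isolated singularities, and give its regular part the induced metric. Then the $L^2$ cohomology of the regular part is finite dimensional, and the Laplacian of its $L^2$ de Rham complex has discrete spectrum in every degree.
\end{corollary}

The organizing idea has a parallel in work of Friedman \cite{Fr}. The K\"unneth theorem for intersection homology fails in general when a product is filtered by total codimension. He showed that it holds once the two filtrations are kept apart and each factor receives its own perversity. We too keep several filtrations apart. A subanalytic set can be cut into products of intervals whose lengths tend to zero at unrelated rates, and no single filtration records these rates. We therefore weight a chain according to the whole list of the dimensions of its coordinate projections. The product formula then removes the factors one at a time, thinnest first. The homotopy that removes a factor is as small as the factor is short, and this leaves enough room to absorb the errors.

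We use two ideas from earlier work. Our coordinates are a variant of Valette's Lipschitz triangulations \cite{V1} and rest on two of his theorems. The change of norm made after each factor is removed imitates Deligne's d\'ecalage \cite{De}.

Section \ref{S: background} collects definitions and the results we quote. The main theorem is stated in Section \ref{S: main} and proved in Section \ref{S: proof}. Section \ref{S: exceptional} describes what is left open: for non-isolated singularities, we do not know what happens at the finitely many excluded exponents, and $p=2$ may be among them. The Appendix proves two geometric lemmas.

\section{Background}\label{S: background}

We write $f\lesssim g$ if $f\le Cg$ for some constant $C$, and $f\asymp g$ if $f\lesssim g\lesssim f$. Constants $c,C>0$ may change from line to line.

\paragraph{Subanalytic sets.} Subanalytic always means globally subanalytic; see \cite{V5} for the general theory. Throughout, $M\subset\R^N$ is a bounded subanalytic set that is a smooth submanifold of dimension $n$. We put $\fr M=\bar M-M$ and $\rho(z)=\dist(z,\fr M)$. We may assume $N\geq2$. We also assume $\fr M\neq\emptyset$, since otherwise $M$ is a closed manifold and everything below is classical.

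We need the following results of Valette \cite{V1}; see also \cite[Chapter 3]{V5}.

\begin{theorem}[Valette]\label{T: Valette}
\begin{enumerate}
\item If a subanalytic subset of $\R^k$ has empty interior, then some subanalytic bi-Lipschitz homeomorphism of $\R^k$ carries it into the union of the graphs of finitely many subanalytic Lipschitz functions $\R^{k-1}\to\R$.
\item If $f\geq0$ is a subanalytic function on $\R^k$, there is a finite subanalytic partition of $\R^k$ on each member of which $f$ is zero or is comparable to a product of powers of distances to subanalytic sets.
\end{enumerate}
\end{theorem}

\paragraph{$L^p$ cohomology.} For $1\le p<\infty$, let $H^*_p(M)$ be the cohomology of the complex of $L^p$ forms on $M$ whose distributional differentials are also $L^p$. No boundary condition is imposed. For $p=2$ this is a Hilbert complex \cite{BL}, and its Laplacian is the self-adjoint operator $dd^*+d^*d$.

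\paragraph{Flat forms.} A form is \emph{flat} if it and its differential are locally bounded. Flat forms can be pulled back by locally Lipschitz maps, with the expected bounds, and they satisfy the usual homotopy formula \cite{Wh}. Locally bi-Lipschitz homeomorphisms preserve the distributional differential of locally integrable forms \cite{GKS}.

\section{Finiteness theorems}\label{S: main}

\begin{question}
For which $M$ and $p$ is $H^*_p(M)$ finite dimensional?
\end{question}

\begin{theorem}\label{T: main}
Let $M\subset\R^N$ be a bounded subanalytic smooth submanifold.
\begin{enumerate}
\item $H^*_p(M)$ is finite dimensional for all $p\in[1,\infty)$ outside a finite set that depends on $M$.
\item If $\fr M$ is finite, then $H^*_p(M)$ is finite dimensional for every $p\in[1,\infty)$. More precisely, the closed $L^p$ forms that have a primitive $\eta$ with $\rho^{-1/4}\eta\in L^p$ form a subspace of finite codimension in the space of all closed $L^p$ forms.
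\end{enumerate}
\end{theorem}

\begin{remark}
A bounded operator between Banach spaces whose image has finite codimension has closed image. So whenever the theorem applies, we obtain the Poincar\'e inequality $\inf_{d\zeta=0}\|\eta-\zeta\|_p\le C\|d\eta\|_p$ for $L^p$ forms $\eta$ of every degree.
\end{remark}

The next statement contains Corollary \ref{C: intro}.

\begin{corollary}
If $\fr M$ is finite, the Laplacian of the $L^2$ complex of $M$ has discrete spectrum.
\end{corollary}
\begin{proof}
The cohomology is finite dimensional, so by the Hodge decomposition \cite{BL} it suffices to show that $\operatorname{dom}(d)\cap(\ker d)^\perp$, with the graph norm, embeds compactly in $L^2$. Let $Z_0$ be the space of closed $L^2$ forms having a primitive in $\rho^{1/4}L^2$. It is the bounded image of a Hilbert space and has finite codimension among the closed forms. Hence it is closed, and $d$ has a bounded linear right inverse $J:Z_0\to\rho^{1/4}L^2$.

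We may restrict to the closed subspace of finite codimension on which $d\alpha\in Z_0$. Suppose that $\alpha_i\perp\ker d$ lie in this subspace and tend to $0$ weakly in the graph norm. The $\alpha_i$ are coclosed, so interior elliptic estimates and Rellich's theorem give $\alpha_i\to0$ in $L^2$ of the compact set $M\cap\{\rho\ge\epsilon\}$. Since $\alpha_i-Jd\alpha_i$ is closed,
$$\|\alpha_i\|^2=(\alpha_i,Jd\alpha_i)\lesssim\|\alpha_i\|_{L^2(\rho\geq\epsilon)}+\epsilon^{1/4}.$$
As $\epsilon$ is arbitrary, $\alpha_i\to0$ in $L^2$.
\end{proof}

\section{Proof of Theorem \ref{T: main}}\label{S: proof}

We first prove a finiteness statement for weighted cochains on a polyhedral cone. We then convert closed $L^p$ forms into such cochains.

\subsection{Multifiltered cochains}

Let $\Delta_k=\{s\in\R^k:0\le s_1\le\dots\le s_k\}$, let $\Delta_0$ be a point, and put $s_0=0$. We write $s=(s',s_k)$ and $\pi(s)=s'$, and we regard $s_k$ as the height. In the application, the $j$th direction will have length $e^{-s_j}$.

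For a convex polytope $P\subset\Delta_k$, let $I(P)$ be the set of $j$ such that the projection of $P$ to the first $j$ coordinates has larger dimension than its projection to the first $j-1$. Put
$$v_s(P)=\exp\Big(-\sum_{j\in I(P)}s_j\Big).$$
We call $P$ \emph{vertical} if $k\in I(P)$. Note that $I(\pi P)=I(P)-\{k\}$. Also, $j\in I(P)$ exactly when some vector tangent to $P$ has its first nonzero entry in position $j$. Hence a facet $P'$ of $P$ has $I(P')$ equal to $I(P)$ with one element deleted, and
\begin{equation}\label{E: facet}
v_s(P')\le e^{s_k}v_s(P).
\end{equation}

\begin{definition}
A \emph{coefficient system} $\G$ on $\Delta_k$ consists of the following data.
\begin{enumerate}
\item A finite arrangement of affine hyperplanes, including the walls of $\Delta_k$. It cuts $\Delta_k$ into relatively open convex \emph{cells}.
\item A finite dimensional real cochain complex $(\G(Q),\delta)$ for each cell $Q$, and chain maps $g:\G(Q')\to\G(Q)$ for $Q'\subset\bar Q$, compatible with composition.
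\item For $s\in\bar Q$, a norm on $\G(Q)$ of the form $|v|_s=\max_ie^{\ell_i(s)}|x_i(v)|$. Here the $\ell_i$ are finitely many affine functions, and each $x_i$ is a linear functional on a single degree of $\G(Q)$.
\end{enumerate}
We require that $|gv|_s\lesssim|v|_s$ for $s\in\bar Q'$, and that $|\delta v|_s\lesssim e^{s_k}|v|_s$.
\end{definition}

We may always refine the arrangement and replace the norms by uniformly equivalent ones. Add the hyperplanes $\ell_i=\ell_j$. On each cell, list the $x_i$ in order of decreasing $\ell_i$ and discard those that are linear combinations of earlier ones. The $x_i$ then become coordinates, and we write $v_i=x_i(v)$. Next add the vertical hyperplanes through the pairwise intersections of the nonvertical ones. Every cell is then a \emph{graph} or a \emph{band} over a cell of $\Delta_{k-1}$, and a band has an affine floor and, if its fibers are bounded, an affine ceiling. Over a face of its base, a band either remains a single band or collapses to a graph. We call such a system \emph{adapted}. On a band we put $m_i=\bd\ell_i/\bd s_k$.

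A \emph{cochain} $c$ assigns a vector $c(P)\in\G(Q)$ to each oriented compact convex polytope $P$ whose relative interior lies in a cell $Q$. It must change sign with the orientation and be additive under subdivision. No continuity is required. The differential is
$$Dc(P)=c(\bd P)+(-1)^{\dim P}\delta c(P),$$
where the values on facets are carried into $\G(Q)$ by $g$. Refining the arrangement does not change this complex.

Let $f$ be a positive function that varies by a bounded factor on unit balls. We write $c=O(f)$ if
$$|c(P)|_s\lesssim f(s)\,v_s(P)$$
for all simplices $P$ of diameter at most $1$ and all $s\in P$. The same bound then holds for polytopes of bounded diameter with a bounded number of facets. By \eqref{E: facet},
\begin{equation}\label{E: D}
c=O(f)\quad\text{implies}\quad Dc=O(e^{s_k}f).
\end{equation}

\begin{proposition}\label{P: chamber}
For every coefficient system on $\Delta_k$, $k\geq1$, there are $\gamma>0$ and $C$ with the following properties.
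\begin{enumerate}
\item[(A)] Among the cocycles that are $O(e^{\gamma s_k})$, those having a primitive that is $O((1+s_k)^Ce^{-s_1/2})$ form a subspace of finite codimension.
\item[(B)] Among the cocycles that are $O(e^{-\epsilon s_k})$ for some $\epsilon>0$, those having a primitive that is $O(e^{-\gamma s_k})$ form a subspace of finite codimension.
\end{enumerate}
\end{proposition}

\subsection{Induction steps}

We prove the proposition by induction on $k$, treating (A) and (B) together. Let $\G$ be adapted, and let $\omega=O(e^{\alpha s_k})$ be a cocycle, where $\alpha=\gamma$ in case (A) and $\alpha=-\epsilon$ in case (B). We may take $|\alpha|$ smaller than $1/2$ and smaller than every nonzero $|m_i|$ and $|m_i+1|$. The constructions below depend only on the sign of $\alpha$, and they are linear in $\omega$.

For a nonvertical polytope $P$ in the closure of a band, let $\underline P$ be its vertical projection to the floor, and let $TP$ be the prism between $\underline P$ and $P$. Degenerate prisms count as zero, and for vertical $P$ we put $TP=0$ and $\underline P=0$. We orient the prisms so that
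\begin{equation}\label{E: prism}
\bd TP+T\bd P=P-\underline P.
\end{equation}
In a band with no ceiling we also have the infinite prism $T^\infty P$ above $P$, oriented so that $\bd T^\infty P+T^\infty\bd P=P$. We estimate values on prisms by cutting them into slices of unit height. If $P$ is nonvertical, the slice $P_t$ at height $t$ has $v_{(s',t)}(P_t)=e^{-t}v_s(P)$.

\paragraph{Removing the unbounded bands.} The bands with no ceiling fill the region $s_k>a(s')$, where $a$ is continuous and piecewise affine. For $P$ in such a band, define
$$h(P)_i=\begin{cases}\omega(TP)_i,&m_i+1<\alpha,\\ \omega(T^\infty P)_i,&m_i+1>\alpha,\end{cases}$$
and let $h=0$ on all other cells. The slice at height $t$ contributes
$$\lesssim e^{m_i(s_k-t)}e^{(\alpha-1)t}v_s(P)=e^{(\alpha-1)s_k}e^{(m_i+1-\alpha)(s_k-t)}v_s(P)$$
to $e^{\ell_i(s)}|h(P)_i|$. In both cases we sum a convergent geometric series. Thus $h=O(e^{(\alpha-1)s_k})$, and by \eqref{E: D} the cocycle $\omega_1=\omega-Dh$ is $O(e^{\alpha s_k})$.

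Let $P$ be a vertical polytope contained in $\{s_k>a\}$. Its nonvertical facets lie in the same band as $P$, and $h$ vanishes on $P$ and on its vertical facets. Since $T\bd P=T^\infty\bd P=P$, we get $\omega_1(P)=0$. Applying $D\omega_1=0$ to prisms, we see that for nonvertical $P$ in this region, $\omega_1(P)$ depends only on $\pi P$.

For a band $Q$ with no ceiling, let $V(Q)$ consist of the $v\in\G(Q)$ for which both $|v|_s$ and $|\delta v|_s$ are $\lesssim e^{\alpha s_k}$ along each vertical ray. This is a subcomplex, and the maps $g$ preserve it. By the previous paragraph and the identity $\delta\omega_1(P)=\pm\omega_1(\bd P)$, the values of $\omega_1$ in $\{s_k>a\}$ lie in $V$. A vector of $V$ involves only coordinates with $m_i<\alpha$. So, for $s_k\geq a+1$,
\begin{equation}\label{E: V}
|v|_s\lesssim e^{-\kappa(s_k-a)}|v|_{(s',a+1)},\qquad v\in V,
\end{equation}
with $\kappa=0$ in case (A) and with a fixed $\kappa>0$ in case (B).

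Let $\G_1$ be the system that equals $\G$ below the graph of $a+1$, equals $V$ on this graph, and is zero above it. Then $\omega_1$ restricts to a cocycle for $\G_1$. Any primitive of the restriction extends to a primitive of $\omega_1$ for $\G$: pull it back by the vertical retraction onto the graph of $a+1$. The size of the extension is controlled by \eqref{E: V}.

\paragraph{Removing the last factor.} Refine $\G_1$ so that it is adapted. It is supported in
\begin{equation}\label{E: support}
s_{k-1}\le s_k\le C(1+s_{k-1}).
\end{equation}
For a cell $Q'$ of $\Delta_{k-1}$, let $(\G'(Q'),\delta')$ be the cellular cochain complex of the fiber over $Q'$ with coefficients in $\G_1$:
$$\G'(Q')=\bigoplus_\Gamma\G_1(\Gamma)\ \oplus\ \bigoplus_B\G_1(B)[-1].$$
The sums run over the graphs $\Gamma$ and the bands $B$ with ceilings that lie over $Q'$. The maps $g$ induce structure maps for $\G'$; the component in $B$ is zero if $B$ collapses over the face in question. For a polytope $P$ in $Q'$, let $P_\Gamma$ and $P_B$ be the parts of $\bar\Gamma$ and $\bar B$ above $P$, and put
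$$Sc(P)=\big(c(P_\Gamma),\,c(P_B)\big)_{\Gamma,B}.$$
With the usual signs, the formula for the boundary of a product shows that $S$ commutes with $D$.

We first give $\G'(Q')$ a provisional norm $\|\cdot\|_{s'}$, the maximum of norms on the summands. On $\G_1(\Gamma)$ we use the norm at the point of $\bar\Gamma$ above $s'$. On $\G_1(B)$ we use
$$\max_i\ \exp\Big(\min_t\big(\ell_i(s',t)+t\big)\Big)\,|v_i|,$$
where $t$ runs over the fiber of $\bar B$. For each $i$ the minimum is attained always at the floor or always at the ceiling, so it is affine in $s'$. This norm is equivalent to the infimum of $\sum_te^t|v^{(t)}|_{(s',t)}$ over finite decompositions $v=\sum_tv^{(t)}$, which shows that the structure maps are bounded. Now put
$$|v|_{s'}=\max\big(\|v\|_{s'},\ e^{-s_{k-1}}\|\delta'v\|_{s'}\big).$$
Since $\delta'\delta'=0$, we have $|\delta'v|_{s'}\le e^{s_{k-1}}|v|_{s'}$. So $\G'$ is a coefficient system on $\Delta_{k-1}$. We need three facts about $S$.

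\subparagraph{The size of $S\omega_1$.} By slicing and \eqref{E: support}, in the provisional norm,
\begin{equation}\label{E: S}
S\omega_1=O(e^{C\gamma s_{k-1}})\ \text{ in case (A)},\qquad S\omega_1=O(e^{-\epsilon s_{k-1}/2})\ \text{ in case (B)}.
\end{equation}
As $S\omega_1$ is a cocycle, $\delta'S\omega_1(P)=\pm S\omega_1(\bd P)$. By \eqref{E: facet} for $\Delta_{k-1}$, the same bounds therefore hold in the norm $|\cdot|_{s'}$.

\subparagraph{A right inverse.} Let $\beta=O(f)$ be a cochain for $\G'$. For $P$ in a graph $\Gamma$, let $E\beta(P)$ be the $\Gamma$ component of $\beta(\pi P)$. For a band $B$ and a coordinate $i$, choose the end of $B$ at which $\ell_i+s_k$ is least. If $P\subset\bar B$ is vertical and has a facet $P'$ in that end, let $E\beta(P)_i$ be the $(B,i)$ component of $\beta(\pi P')$, with the induced orientation. Otherwise let it be zero. Then $E\beta$ is additive, $SE\beta=\beta$, and $E\beta=O(f\circ\pi)$ by the choice of the norms.

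\subparagraph{The kernel.} Suppose that $Dc=0$ and $Sc=0$. Put $Kc(P)=c(TP)$ for $P$ in a band, and $Kc=0$ on graphs. The cochain $c$ vanishes on graphs and on prisms that reach from floor to ceiling. Hence $Kc(\bd P)=c(T\bd P)$ and $c(\underline P)=0$, and \eqref{E: prism} gives $DKc=c$.

For the same reason, $Kc(P)$ is also, up to sign, the value of $c$ on the prism between $P$ and the ceiling. To estimate $Kc(P)_i$, use the prism on the side toward which $\ell_i$ is nondecreasing. If $c=O(e^{s_k}f\circ\pi)$, each slice contributes $\lesssim f(s')v_s(P)$ to $e^{\ell_i(s)}|Kc(P)_i|$. By \eqref{E: support},
\begin{equation}\label{E: K}
Kc=O\big((1+s_{k-1})\,f\circ\pi\big).
\end{equation}

\paragraph{Completing the induction.} Suppose that $S\omega_1=D\beta$ with $\beta=O(f)$. Then $\omega_1-DE\beta$ is a cocycle in the kernel of $S$, so
$$\eta=E\beta+K(\omega_1-DE\beta)$$
is a primitive of $\omega_1$ for $\G_1$. We have $DE\beta=O(e^{s_k}f)$ by \eqref{E: D}, and $\omega_1=O(e^{s_k}e^{-s_{k-1}/2})$ because $s_k\geq s_{k-1}$. So \eqref{E: K} gives
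\begin{equation}\label{E: eta}
\eta=O\big((1+s_{k-1})(f+e^{-s_{k-1}/2})\big).
\end{equation}
Extend $\eta$ above the graph of $a+1$. Then $h+\eta$ is a primitive of $\omega$, and $h=O(e^{-s_k/2})$.

If $k=1$, then $S\omega_1$ lies in a finite dimensional space. On the subspace of finite codimension where it vanishes we take $\beta=0$. Then $\eta$ vanishes at $a+1$, so its extension has bounded support. This proves both (A) and (B).

If $k>1$ and $\gamma$ is small, \eqref{E: S} lets us apply the induction hypothesis to $S\omega_1$. On a subspace of finite codimension we obtain $\beta$ with $f=(1+s_{k-1})^Ce^{-s_1/2}$ in case (A), and with $f=e^{-\gamma's_{k-1}}$ for a fixed $\gamma'>0$ in case (B). The required bounds follow from \eqref{E: eta}, \eqref{E: support}, and \eqref{E: V}, after decreasing $\gamma$ and increasing $C$. This proves Proposition \ref{P: chamber}.\hfill\qedsymbol

\subsection{From forms to cochains}

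Write $\lambda=1/p$. The following two lemmas are proved in the Appendix. The first replaces $M$ by a weighted open set.

\begin{lemma}\label{L: tube}
There are $c>0$ and an integer $A\geq1$ with the following properties. Put $U=\{z:\dist(z,M)<c\rho(z)^A\}$ and $w=\rho^{-A(N-n)}$. Then $U$ is bounded, open, and subanalytic, and $\int_Uw<\infty$. There are linear maps $\omega\mapsto\tilde\omega$ from forms on $M$ to forms on $U$, and $R$ in the opposite direction, which commute with $d$ and satisfy:
\begin{enumerate}
\item if $\omega\in L^p(M)$, then $\tilde\omega$ is smooth, $\tilde\omega\in L^p(U,w)$, and $|\tilde\omega|\lesssim\rho^{-An\lambda}$;
\item $R$ maps $\rho^bL^p(U,w)$ into $\rho^bL^p(M)$ for every $b\geq0$;
\item if $\omega\in L^p(M)$ is closed, then $\omega-R\tilde\omega$ has a primitive in $\rho L^p(M)$.
\end{enumerate}
\end{lemma}

It is therefore enough to find primitives on $U$. Call a function \emph{conewise linear} if it is continuous and is linear on each of finitely many polyhedral cones that cover its domain. Two such functions with bounded difference are equal.

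\begin{lemma}\label{L: cubes}
After a subanalytic bi-Lipschitz change of coordinates, $\R^N$ has a cylindrical cell decomposition, defined by subanalytic Lipschitz functions $\xi_{k,1}\le\xi_{k,2}\le\cdots$ on $\R^{k-1}$ for $1\le k\le N$, with the following properties. The set $U$ is a union of cells. Write an open cell in $U$ as
$$x_k=\xi_k(x_1,\dots,x_{k-1})+u_k\,\varphi_k(x_1,\dots,x_{k-1}),\qquad0<u_k<1,$$
and put $\tau_k=\log(u_k/(1-u_k))$. Then $\varphi_k\asymp e^{-f_k}$ and $\rho\asymp e^{-r}$ on the cell, where $f_k(\tau_1,\dots,\tau_{k-1})$ and $r(\tau_1,\dots,\tau_N)$ are conewise linear.
\end{lemma}

\paragraph{Cubes.} We call the open cells in $U$ \emph{cubes} and identify each with $\R^N$ by means of $\tau$. A \emph{box} is a unit lattice cube in these coordinates. Since $\varphi_k$ and $\rho$ are bounded, $f_k\geq0$ and $r\geq0$. Put $\sigma_k=|\tau_k|+f_k$. We claim that the Euclidean metric is uniformly equivalent to each of
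\begin{equation}\label{E: metric}
\sum_ke^{-2\sigma_k}d\tau_k^2\qquad\text{and}\qquad\sum_ke^{-2\sigma_k}d\sigma_k^2.
\end{equation}
For the first, note that $dx_k-\varphi_kdu_k$ is a bounded combination of $dx_1,\dots,dx_{k-1}$, and that $du_k/d\tau_k\asymp e^{-|\tau_k|}$. For the second, suppose that $f_k$ depends on $\tau_j$ on some open cone of linearity. Deep inside this cone, a bounded change of $\tau_j$ doubles $\varphi_k$ while moving the point a distance $\lesssim e^{-\sigma_j}$. As $\varphi_k$ is Lipschitz, $e^{-f_k}\lesssim e^{-\sigma_j}$ there, and so $\sigma_k\geq\sigma_j$ on the cone by homogeneity. The matrix expressing the $e^{-\sigma_k}d\sigma_k$ in terms of the $e^{-\sigma_k}d\tau_k$ is therefore bounded and triangular, with diagonal entries $\pm1$. This proves the claim.

Let $s=(s_1,\dots,s_N)$ be the increasing rearrangement of $\sigma$; then $s_N\asymp|\tau|$. The $w$-measure of a box is comparable to $e^{-\nu}$, where $\nu=\sum_k\sigma_k-A(N-n)r$. Since $\int_Uw<\infty$, the conewise linear function $\nu$ is positive away from the origin. Put
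$$G=\tfrac34\min(Anr,\nu)+\tfrac14\nu,\qquad\text{so that}\qquad cs_N\le G\le\nu\le Cs_N.$$

\paragraph{Collars.} Let $F\subset U$ be a cell of dimension $N-1$. Exactly one of its coordinates, say $x_j$, is given by a graph. It separates two cubes, and the coordinates $\tau'=(\tau_k)_{k\neq j}$ extend across it. As we approach $F$ with $\tau'$ fixed, $\rho$ and the $\varphi_k$ with $k\neq j$ have positive limits. Hence $r$ and the $\sigma_k$ with $k\ne j$ depend only on $\tau'$ in a conical neighborhood of the relevant half of the $\tau_j$ axis. They are the same functions of $\tau'$ on the two sides of $F$, by uniqueness.

Put $t_F(\tau')=L(1+\max_{k\neq j}\sigma_k(\tau'))$. The \emph{collar} of $F$ consists of $F$ and the regions $\sigma_j>t_F$ on its two sides. We take $L$ so large that the collars lie in the neighborhoods just described, are disjoint, and satisfy
\begin{equation}\label{E: collar}
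\nu\geq Anr+s_N/2.
\end{equation}
With $y=\pm e^{-\sigma_j}$ on the two sides, the collar is $\{|y|<e^{-t_F}\}$, and its metric is equivalent to $dy^2+\sum_{k\neq j}e^{-2\sigma_k}d\tau_k^2$. Let $U^\circ$ be the union of the cubes and the cells $F$. Its complement in $U$ has codimension at least two.

\paragraph{Three homotopies.} Let $\omega$ be a closed $L^p$ form on $M$. In the new coordinates, $\tilde\omega$ is a closed flat form with $|\tilde\omega|\lesssim e^{\lambda Anr}$. We modify it three times.

First, let $\psi$ be an odd Lipschitz function on $[-1,1]$ that vanishes on $[-1/2,1/2]$, with $\psi(1)=1$ and $|\psi|\le1$. Let $\Phi$ replace $y$ by $e^{-t_F}\psi(e^{t_F}y)$ in each collar and be the identity elsewhere. The maps in the linear homotopy from the identity to $\Phi$ are uniformly Lipschitz for the metric above, and they move points by $\lesssim e^{-t_F}\le e^{-s_1}$. Put $\omega_1=\Phi^*\tilde\omega$. Then $\tilde\omega-\omega_1=d\eta_1$ on $U^\circ$, where $\eta_1$ is supported in the collars, and
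$$|\omega_1|+e^{s_1}|\eta_1|\lesssim e^{\lambda Anr}.$$
By \eqref{E: collar}, both $\omega_1$ and $e^{s_1}\eta_1$ lie in $L^p(U,w)$.

Second, on each cube let $\omega_2$ be the average of the $\tau$-translates of $\omega_1$ against a fixed smooth probability measure on the unit ball. These translations distort \eqref{E: metric} by a bounded factor and move points by $\lesssim e^{-s_1}$. So $\omega_1-\omega_2=d\eta_2$ with $e^{s_1}\eta_2\in L^p(U,w)$. The supremum of $|\omega_2|$ on a box is bounded by a multiple of the mean of $|\omega_1|$ on the adjacent boxes. H\"older's inequality and the pointwise bound on $\omega_1$ then give
\begin{equation}\label{E: pointwise}
|\omega_2|\lesssim\min(e^{\lambda Anr},e^{\lambda\nu})\le e^{\lambda G}.
\end{equation}

Third, in the variable $\tau_k$, let $\Pi_k$ interpolate functions linearly between the integers and replace $1$-forms by their means on unit intervals. Let $H_k$ integrate the $d\tau_k$ component of $1-\Pi_k$ from the preceding integer. Then $1-\Pi_k=dH_k+H_kd$. The product $\Pi_1\cdots\Pi_N$ integrates a form over the faces of the boxes and then applies the cubical Whitney map $W$. Put $\eta_3=\sum_k\Pi_1\cdots\Pi_{k-1}H_k\omega_2$. Then
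$$\omega_2-W\Big(\int\omega_2\Big)=d\eta_3,\qquad e^{s_1}\eta_3\in L^p(U,w).$$

The forms $\eta_1,\eta_2,\eta_3$ are $\lesssim e^{\lambda Anr}$, hence locally bounded on $U$. There is a constant $C_0$ such that, on the \emph{inner collars} $\sigma_j>t_F+C_0$, each of $\omega_2,\eta_2,\eta_3$ is pulled back from a single form on $F$ by $\tau'$, on both sides. The identities above therefore hold across the cells $F$, that is, on all of $U^\circ$.

\paragraph{Folding.} Delete the inner collars from the cubes, and glue the two boundary pieces belonging to each $F$ by means of $\tau'$. The result is a polyhedron $X$, on which $s$ and $G$ are well defined and piecewise affine. The map $s:X\to\Delta_N$ is injective on each of finitely many affine pieces, since $\sigma$ is triangular in $\tau$ with diagonal entries $\pm1$.

Choose an arrangement such that the preimage of each cell $Q$ is a disjoint union of sheets, each mapping isomorphically onto $Q$ and with $G$ affine on it. Fix $\lambda_0\in[0,1]$. Let $\G(Q)$ be the space of real functions on the set of sheets, in degree $0$, with the weight $e^{-\lambda_0G}$ on each sheet. This is a coefficient system on $\Delta_N$. Its cochains are the additive functionals on polyhedral chains in $X$. Integration of $\omega_2$ defines a cocycle $c_\omega$, which depends linearly on $\omega$.

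The weights $v_s$ agree with volumes in the following sense. The tangent plane of a polytope $P$ has a nonzero Pl\"ucker coordinate at the index set $I(P)$. Every other index set $J$ with nonzero coordinate is termwise at least $I(P)$, so that $\sum_Js_j\geq\sum_{I(P)}s_j$. By \eqref{E: metric}, the volume element of $P$ is thus $\lesssim v_s(P)$ times its volume element in the $s$ coordinates. The two are comparable if the tangent plane ranges over a finite set. From \eqref{E: pointwise} we conclude that
\begin{equation}\label{E: input}
c_\omega=\begin{cases}O(e^{C(\lambda-\lambda_0)s_N}),&\lambda\geq\lambda_0,\\ O(e^{-c(\lambda_0-\lambda)s_N}),&\lambda<\lambda_0.\end{cases}
\end{equation}

\begin{lemma}\label{L: return}
Suppose that $c_\omega=D\beta$ with $\beta=O(f)$, where $f\lesssim(1+s_N)^C$. Let $b\geq0$. If
\begin{equation}\label{E: sum}
\sum_{\text{boxes}}f^p\,e^{p\lambda_0G+pbr-\nu}<\infty,
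\end{equation}
then $\tilde\omega=d(\eta_1+\eta_2+\eta_3+\eta_4)$ on $U$, with $\eta_4\in\rho^bL^p(U,w)$.
\end{lemma}
\begin{proof}
Let $q$ retract the cubes onto $X$, fixing $\tau'$ in the inner collars. For a face $e$ of a box, put $\beta_0(e)=\beta(q_*e)$. Since $\omega_2=q^*\omega_2$, the coboundary of $\beta_0$ is $\int\omega_2$. Put $\eta_4=W\beta_0$. Sufficiently near each $F$ this form is pulled back from $F$, on both sides. So $\tilde\omega=d\sum\eta_i$ on $U^\circ$.

The chain $q_*e$ is a union of boundedly many simplices, whose tangent planes come from a finite set. The map $q$ is uniformly Lipschitz for \eqref{E: metric}, because $\sigma_j\geq\sigma_k$ in a collar. The comparison of $v_s$ with volumes gives $|\eta_4|\lesssim fe^{\lambda_0G}$, where the right side is evaluated after applying $q$. In an inner collar, $r$ is independent of $\sigma_j$ and the measures of the boxes decrease geometrically. So \eqref{E: sum} implies $\eta_4\in\rho^bL^p(U,w)$.

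It remains to cross $U-U^\circ$. On a compact subset of $U$ the function $r$ is bounded, so
$$|\eta_4|\lesssim(1+s_N)^C\exp\Big(\tfrac14\sum_k\sigma_k\Big).$$
A box has volume $\asymp\exp(-\sum_k\sigma_k)$, and hence $\eta_4\in L^2_{\mathrm{loc}}(U)$. The other $\eta_i$ and $\tilde\omega$ are locally bounded. A subanalytic set of codimension at least two can locally be cut off by functions whose differentials tend to $0$ in $L^2$. The equation therefore holds on $U$.
\end{proof}

\subsection{Conclusion}

The number of boxes with $s_N\le t$ grows polynomially in $t$. So \eqref{E: sum} holds whenever its terms are $\lesssim e^{-cs_N}$.

\paragraph{Arbitrary singularities.} Fix $\lambda_0\in[0,1]$, and let $\gamma$ be the constant of Proposition \ref{P: chamber} for the corresponding system $\G$. Take $b=0$, and let $\lambda\in(0,1]$ be close to $\lambda_0$ but different from it.

\subparagraph{Case 1: $\lambda>\lambda_0$.} By \eqref{E: input}, part (A) of the proposition applies to $c_\omega$. For $\omega$ in a subspace of finite codimension we obtain $\beta$ with $f=(1+s_N)^C$. Since $p\lambda_0<1$ and $G\le\nu$,
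$$p\lambda_0G-\nu\le-(1-p\lambda_0)\nu\le-cs_N.$$

\subparagraph{Case 2: $\lambda<\lambda_0$.} Now part (B) applies and gives $f=e^{-\gamma s_N}$, with $\gamma$ independent of $\lambda$. For $\lambda$ close enough to $\lambda_0$,
$$p\lambda_0G-\nu-p\gamma s_N\le p(\lambda_0-\lambda)G-p\gamma s_N\le-\tfrac12p\gamma s_N.$$

\medskip

In both cases \eqref{E: sum} holds. By Lemmas \ref{L: return} and \ref{L: tube}, every $\omega$ in a subspace of finite codimension has an $L^p$ primitive. Thus each $\lambda_0\in[0,1]$ has a punctured neighborhood in which $H^*_{1/\lambda}(M)$ is finite dimensional. Compactness of $[0,1]$ proves part (1) of the theorem.

\paragraph{Isolated singularities.} Suppose that $\fr M$ is finite. A box has Euclidean diameter $\gtrsim e^{-s_1}$. It is also a connected set lying within distance $Ce^{-r}$ of a finite set, so its diameter is $\lesssim e^{-r}$. By homogeneity, $r\le s_1$. In particular $\eta_1,\eta_2,\eta_3\in\rho L^p(U,w)$.

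Take $\lambda_0=\lambda$ and $b=1/4$. Part (A) applies and gives $f=(1+s_N)^Ce^{-s_1/2}$. Since
$$G-\nu=-\tfrac34\max\Big(0,\sum_k\sigma_k-ANr\Big)\le-\tfrac34\max(0,s_N-ANs_1),$$
we have
$$G-\nu+\tfrac14pr-\tfrac12ps_1\le-\tfrac34\max(0,s_N-ANs_1)-\tfrac14s_1\le-cs_N.$$
So \eqref{E: sum} holds. By Lemmas \ref{L: return} and \ref{L: tube}, every $\omega$ in a subspace of finite codimension has a primitive in $\rho^{1/4}L^p(M)$. This proves part (2).\hfill\qedsymbol

\section{Exceptional exponents}\label{S: exceptional}

If $\fr M$ has positive dimension, our argument does not decide the question at the finitely many excluded values of $p$. We know of no example in which the cohomology is infinite dimensional.

The obstacle is the difference between (A) and (B). A coordinate with $m_i=0$ on an unbounded band can contribute to $V$ in the first case but not in the second. Whether the corresponding form is $L^p$ depends on the polynomial factors in $s$ that we discarded in \eqref{E: S} and \eqref{E: K}. For isolated singularities the gain $e^{-s_1/2}$ outweighs these factors. Along a singular stratum of positive dimension, $s_1$ can stay bounded, and there is no gain.

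The following weaker statement holds with no exceptions.

\begin{corollary}
For every bounded subanalytic manifold $M$ and all $1\le q<p<\infty$, the natural map $H^*_p(M)\to H^*_q(M)$ has finite rank.
\end{corollary}
\begin{proof}
The map is defined because $M$ has finite volume. It factors through $H^*_t(M)$ for every $t\in(q,p)$, and Theorem \ref{T: main} applies to all but finitely many such $t$.
\end{proof}

\appendix

\section{Appendix: Tubes and cubes}

\begin{proof}[Proof of Lemma \ref{L: tube}]
Let $P_M$ be the nearest point projection to $M$. For $x\in M$, consider the radii $\epsilon\le1$ such that $P_M$ is defined and smooth on $B(x,\epsilon)$, with $\|D^2P_M\|\le1/\epsilon$, and $M\cap B(x,\epsilon)$ lies in a $1$-Lipschitz graph over $T_xM$. Their supremum is a subanalytic function of $x$ that is locally bounded below by positive constants. By the \L ojasiewicz inequality it is $\gtrsim\rho^A$ for some integer $A\geq1$.

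For small $c$, then, $P_M$ is a submersion on the tube of radius $10c\rho^A$. Its fibers are normal discs, and its differential is uniformly close to an orthogonal projection. Thus $\int_U(F\circ P_M)\,w\asymp\int_MF$ for functions $F\geq0$ on $M$. In particular $\int_Uw<\infty$, since $M$ has finite volume.

Choose a smooth function $\varrho\asymp c'\rho^A$ on the tube with $|d\varrho|\lesssim c'$, where $c'$ is much smaller than $c$. Let $\theta_v(z)=z+\varrho(z)v$, and let $\mu$ be a smooth probability measure on the unit ball of $\R^N$. Define
$$\tilde\omega=\int(P_M\circ\theta_v)^*\omega\,d\mu(v),\qquad R\eta=\Big(\int\theta_v^*\eta\,d\mu(v)\Big)\Big|_M.$$
Both are smoothing operators that commute with $d$. Up to a constant, $|\tilde\omega(z)|$ is bounded by the mean of $|\omega|$ over a ball in $M$ of radius $\asymp\rho(z)^A$. Likewise $|R\eta(x)|$ is bounded by the mean of $|\eta|$ over a ball in $U$ of radius $\asymp\rho(x)^A$. H\"older's inequality and Fubini's theorem give (1) and (2).

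The form $R\tilde\omega$ is an average of pullbacks of $\omega$ by the maps $P_M\circ\theta_{tv}\circ\theta_{tv'}|_M$ at $t=1$. For $0\le t\le1$ these maps are uniformly $C^1$ close to the identity and have bounded multiplicity. Their velocity in $t$ is $\lesssim\rho^A$. The averaged homotopy formula gives (3).
\end{proof}

\begin{proof}[Proof of Lemma \ref{L: cubes}]
Call a positive function on a bounded open cell \emph{tame} if it is comparable to $e^{-f}$ with $f$ conewise linear in $\tau$. Sums, products, minima, and real powers of tame functions are tame, and so are $u_k$ and $1-u_k$.

We prove the following by induction on $k$. Given finitely many nonnegative subanalytic functions on $\R^k$, there are a change of coordinates and a decomposition as in the lemma such that the zero set of each function is a union of cells, and such that on each bounded open cell the widths $\varphi_j$ are tame and each given function is zero or tame. The lemma follows on taking $\rho$ and the indicator function of $U$. For $k=0$ there is nothing to prove.

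Apply Theorem \ref{T: Valette}(2) to each function. Let $\mathcal Z$ be the finite family consisting of the zero sets, the members of the partitions, the sets whose distance functions occur, and the boundaries of all these sets. By Theorem \ref{T: Valette}(1), we may assume that the boundaries lie in the union of the graphs of subanalytic Lipschitz functions $\xi_i$ on $\R^{k-1}$. Taking maxima and minima, we arrange that $\xi_1\le\xi_2\le\cdots$.

For $Z\in\mathcal Z$ put $Z_i=\{x':(x',\xi_i(x'))\in Z\}$. Apply the induction hypothesis to the differences $\xi_{i+1}-\xi_i$, the indicator functions of the $Z_i$, and the distance functions of the nonempty $Z_i$. Extend the resulting change of coordinates by the identity in $x_k$. The $\xi_i$ remain Lipschitz, and distances change by bounded factors.

The graphs and bands of the $\xi_i$ over the cells of $\R^{k-1}$ form the required decomposition. Each $Z\in\mathcal Z$ is a union of cells. For graphs this follows from the choice of the indicator functions, and for bands it holds because they are connected and miss $\bd Z$. On a bounded open cell, $\dist(x,Z)$ is therefore either zero or equal to $\dist(x,\bd Z)$. Since the $\xi_i$ are Lipschitz,
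$$\dist(x,\bd Z)\asymp\min_i\Big(|x_k-\xi_i(x')|+\dist\big(x',(\bd Z)_i\big)\Big),$$
where the minimum is over the $i$ with $(\bd Z)_i\ne\emptyset$. Each $|x_k-\xi_i(x')|$ equals $u_k\varphi_k$ or $(1-u_k)\varphi_k$ plus a sum of differences $\xi_{l+1}-\xi_l$. So the distance is tame. The cell lies in a single member of each partition, and hence each given function is zero or tame on it.
\end{proof}

\end{document}
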